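\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\En}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\dU}{d_{\mathcal U}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Contour lines of the discrete Gaussian free field:\\ the full range of boundary values}
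\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Give the discrete Gaussian free field on a Jordan domain the boundary values $-a$ on one arc and $b$ on the other. Schramm and Sheffield showed that the interface between the arcs converges as a curve to $\SLE(4;a/\lambda-1,b/\lambda-1)$ when $a,b\ge\lambda$, and that its driving term converges when $a$ and $b$ exceed a small unspecified negative constant. We prove convergence as a curve for all $a,b>-\lambda$. The threshold is sharp: if $b\le-\lambda<a$, the interface collapses onto the boundary. The convergence holds jointly with the field, and extends to all regulated boundary data that stay away from the same threshold.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main result}

Let $TG$ be the triangular lattice with unit edges. A {\bf $TG$-domain} $D$ is the interior of a simple closed path of $TG$. The discrete Gaussian free field (DGFF) on $D$ with boundary values $h_\partial$ is the random function $h$ on the vertices of $\overline D$ that equals $h_\partial$ on $\partial D$ and has density proportional to $\exp\bigl(-\frac12\sum_{uv}(h(u)-h(v))^2\bigr)$, the sum being over edges.

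Mark two midpoints $x_\partial,y_\partial$ of boundary edges. They divide $\partial D$ into the counterclockwise arc $\partial_+$ from $x_\partial$ to $y_\partial$ and the remaining arc $\partial_-$. Each vertex is the center of a closed hexagon of the dual lattice. Give the hexagon of an interior vertex the sign of $h$, and give the hexagons of $\partial_\pm$ the sign $\pm$, whatever the values of $h_\partial$. The {\bf interface} $\gamma$ is the dual path from $x_\partial$ to $y_\partial$ with positive hexagons on its right and negative hexagons on its left.

Let $\lambda=3^{-1/4}\sqrt{\pi/8}$ be the height gap constant of \cite{SS09,SS13}. Here is our main result in informal terms.

\begin{theorem}\label{t.main}
Let $h_\partial=-a$ on $\partial_-$ and $h_\partial=b$ on $\partial_+$. If $a,b>-\lambda$, then as the domain grows, $\gamma$ converges in law to $\SLE(4;a/\lambda-1,b/\lambda-1)$, in the uniform metric on curves. If $b\le-\lambda<a$, then $\gamma$ converges in the same metric to the arc $\partial_+$.
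\end{theorem}

The condition $a,b>-\lambda$ says that both weights exceed $-2$. This is the whole range in which $\SLE(4;\rho_1,\rho_2)$ with force points next to the starting point is defined. Precise statements, with general boundary data, are in \S\ref{ss.precise}.

\subsection{Attaching clusters to the boundary}

When $b<0$, the hexagons of $\partial_+$ are positive only by convention, and the field next to them is negative on average. A negative layer of microscopic width might then run along $\partial_+$ and trap $\gamma$ beneath it. Such a layer is invisible in the scaling limit of the field. To exclude it we must show that large positive clusters make actual contact with the boundary.

The idea is that an arc with boundary value $b\in(-\lambda,0)$ is covered by the theorem of \cite{SS09} if we declare it to be \emph{negative}. An interface with this arc on its negative side converges to an SLE that hits the arc at infinitely many points. Hence, with probability bounded below, a positive cluster comes very close to the arc at as many places as we like. Each of these places offers a new attempt at contact on a smaller scale. Let $q$ be the least contact probability over all scales and positions in a given domain. Unless $q$ is governed by the lattice scale, inclusion--exclusion and a Gaussian decoupling inequality give
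\[
q\ \ge\ 2q-Cq^{4/3}.
\]
Since $q>0$, this bounds $q$ from below independently of the domain.

This single estimate yields both the tightness of $\gamma$ and the boundary estimate that was missing from the height gap theorem of \cite{SS09}.

\subsection{Background and earlier convergence results}

Schramm and Sheffield \cite[Theorems 1.2 and 1.3]{SS09} proved uniform convergence for $a,b\ge\lambda$, where the limit avoids the boundary. They proved convergence of the driving term for $a,b\in[-\Lambda_0,\bar\Lambda]$, where $\Lambda_0=\Lambda_0(\bar\Lambda)>0$ is small and not explicit. In \cite{SS13} they computed $\lambda$ and obtained joint convergence with the field for $a=b=\lambda$. Our proof builds on these papers. In particular we use, and do not reprove, their analysis of the height gap in the bulk.

Related convergence theorems are known for Ginzburg--Landau fields \cite{Mi} and, at one tuned boundary height, for uniform Lipschitz surfaces \cite{OAI}. Aru, Lupu and Sep\'ulveda \cite{ALS} proved Hausdorff convergence to level lines for interfaces of the metric graph field. Those are different curves: at a given level the two models have different crossing probabilities, as Ding, Wirth and Wu \cite{DWW} showed along with crossing bounds for the DGFF with zero boundary values. Criteria for uniform convergence were given by Sheffield and Sun \cite{ShS} and by Kemppainen and Smirnov \cite{KS}; we use the latter. Continuum level lines were developed by Wang and Wu \cite{WW} for piecewise constant boundary data, and by Powell and Wu \cite{PW} for regulated data.

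We know of no earlier convergence result for the DGFF interface below $-\Lambda_0$, and of no earlier proof of its uniform convergence when the limit touches the boundary.

\subsection{Precise statements}\label{ss.precise}

Let $\phi$ map $D$ conformally onto the upper half plane $\HH$, taking $x_\partial$ to $0$ and $y_\partial$ to $\infty$. Set $r_D=\dist(\phi^{-1}(i),\partial D)$. Let $d_*$ be the metric on $\overline\HH\cup\{\infty\}$ pulled back from the unit disc by $z\mapsto(z-i)/(z+i)$. Let $\dU$ be the corresponding uniform distance between curves modulo parametrization. Functions on vertices are extended affinely to triangles. Let $\Gamma$ be the zero boundary Gaussian free field (GFF) on $\HH$, normalized to be the scaling limit of the DGFF. By \cite{SS13}, its height gap is $2\lambda$.

Let $F:\R\to\R$ be bounded, with harmonic extension $u$. Let $\eta$ be a continuous curve from $0$ to $\infty$, coupled with $\Gamma$, that generates Loewner hulls $K_t$ with a continuous driving term. We call $\eta$ a {\bf level line} of $\Gamma+u$ if the following holds at every finite stopping time $\tau$ of $\eta$. Given $\eta[0,\tau]$, the field $\Gamma+u$ on $\HH\setminus K_\tau$ is a GFF with boundary values $-\lambda$ on the left of the curve, $\lambda$ on its right, and $F$ on $\R$.

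Call $F$ {\bf regulated} if it has one-sided limits at every point, including $\infty$. Suppose that $F$ is regulated, that $\inf_{\R_+}F>-\lambda$ and that $\sup_{\R_-}F<\lambda$. By \cite[Theorems 1.2 and 1.3]{PW}, a level line then exists, and any level line is simple and determined by $\Gamma$. It is therefore unique, since a mixture of two such couplings is again one. For $F=-a$ on $\R_-$ and $F=b$ on $\R_+$, its law is $\SLE(4;a/\lambda-1,b/\lambda-1)$ \cite{WW}.

\begin{theorem}\label{t.general}
Fix $0\le\Lambda<\lambda$ and $\bar\Lambda<\infty$. Let $(D_n,\phi_n)$ be marked $TG$-domains with $r_{D_n}\to\infty$. Let $h_n$ be DGFFs on them whose boundary values satisfy
\begin{equation}\label{e.bc}
|h_\partial|\le\bar\Lambda,\qquad h_\partial\ge-\Lambda\ \text{ on }\partial_+,\qquad h_\partial\le\Lambda\ \text{ on }\partial_-.
\end{equation}
Set $u_n=\E h_n$, and suppose that $u_n\circ\phi_n^{-1}$ converges pointwise to the harmonic extension $u$ of a bounded function $F$.
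\begin{enumerate}
\item The pairs $(h_n\circ\phi_n^{-1},\phi_n\circ\gamma_n)$ are tight, the fields as distributions and the curves for $\dU$. Every subsequential limit consists of $\Gamma+u$ and a level line of it.
\item If $F$ is regulated, the pairs converge in law to $\Gamma+u$ and its unique level line.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t.sharp}
Let $h_\partial=-a$ on $\partial_-$ and $h_\partial=b$ on $\partial_+$, with $b\le-\lambda<a$. Then $\dU(\phi\circ\gamma,[0,\infty])\to0$ in probability as $r_D\to\infty$.
\end{theorem}

These two theorems contain Theorem \ref{t.main}. No regularity of $\partial D$ is assumed. The case $a\le-\lambda<b$ is symmetric to Theorem \ref{t.sharp}. We make no claim when both $a$ and $b$ are at most $-\lambda$.

Since the limit in Theorem \ref{t.general}(2) is a function of the field, interfaces of the same field with different marked points converge jointly. This applies in particular to the zero boundary DGFF.

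\subsection{Outline}

Section \ref{s.prelim} sets up notation, proves two Gaussian lemmas and lists the results we quote. Section \ref{s.cross} shows that a lower bound on the contact probability implies tightness, and verifies that bound for the boundary value $0$. Section \ref{s.attach} extends the bound to all values above $-\lambda$ and deduces the height gap. Theorems \ref{t.general} and \ref{t.sharp} are proved in Sections \ref{s.limit} and \ref{s.sharp}.

\section{Preliminaries}\label{s.prelim}

\subsection{Notation and conventions}

Let $\Omega$ be a $TG$-domain. We write $h^0$ for the zero boundary DGFF on $\Omega$, and $\PP_\beta$ for the law of $h^0+\beta$. An edge is {\bf inner} if both its endpoints are interior vertices. Let $\En(f)=\sum_{uv}(f(u)-f(v))^2$, and let $\En^\circ(f)$ be the same sum over inner edges only. The field $h^0$ is a standard Gaussian vector for the norm $\En^{1/2}$.

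A continuous path in $\overline\Omega$ is {\bf negative} if it lies in the union of the hexagons of interior vertices with $h<0$. It is {\bf positive} if it avoids that union. Thus boundary hexagons never obstruct a positive path, and positive and negative paths never meet. Any arc of an interface, pushed slightly to its right, is a positive path.

The existence of a positive path with prescribed geometry is an increasing event. Its probability increases with the boundary values, and increasing events are positively correlated \cite{Pi}. We refer to the last fact as FKG.

A {\bf chart} is a conformal map $\psi$ from $\Omega$ onto $\HH$. Its {\bf size} is $\rho(\psi)=\dist(\psi^{-1}(i),\partial\Omega)$. Once a chart is given, we describe paths by their images. We use the following standard consequences of the Koebe and Beurling estimates.
\begin{itemize}
\item Inner edges and hexagons of interior vertices have bounded hyperbolic diameter. So $\log|\psi|$ varies by at most an absolute constant $C_0$ on such a hexagon, and by at most $C/\dist(u,\partial\Omega)$ along an inner edge $uv$.
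\item If $\tilde\chi$ is Lipschitz with bounded support, then $\En^\circ(\tilde\chi\circ\psi)\le C(\tilde\chi)$. Indeed, $|\psi'(u)|^2$ is comparable to the area of the image of the hexagon of $u$.
\item As $\rho(\psi)\to\infty$, the $d_*$-diameters of the images of the triangles tend to $0$ uniformly.
\end{itemize}
By the last fact, in a large chart we may speak of the interface from a point $x\in\R$ to $\infty$, marking the nearest edge midpoints.

\subsection{Two Gaussian lemmas}

The first lemma localizes the Cameron--Martin bound of \cite[Lemma 3.6]{SS09}.

\begin{lemma}[Perturbation]\label{l.pert}
Let $\chi$ be a function on the interior vertices of $\Omega$. Let $w$ be discrete harmonic in $\Omega$ and zero at each boundary vertex adjacent to $\{\chi\ne0\}$. Let $E$ be an event depending only on the values on $\{\chi=1\}$.
\begin{enumerate}
\item We have $\PP[h^0+w\in E]\le\exp\bigl(\|w\|_\infty^2\,\En^\circ(\chi)/2\bigr)\,\PP[h^0\in E]^{1/2}$.
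\item Suppose that $w$ is random and independent of $h^0$, and that $\E[w(u)^2]\le K$ at all vertices in or adjacent to $\{\chi\neq0\}$. Then
\[
\bigl|\PP[h^0+w\in E]-\PP[h^0\in E]\bigr|\le\bigl(K\En^\circ(\chi)\bigr)^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Set $\chi=0$ on $\partial\Omega$. We may replace $w$ by $g=\chi w$ in the event. On each edge,
\[
(\chi_uw_u-\chi_vw_v)^2=(w_u-w_v)(\chi_u^2w_u-\chi_v^2w_v)+w_uw_v(\chi_u-\chi_v)^2 .
\]
The first terms sum to zero because $w$ is harmonic. The second term vanishes unless the edge is inner. Hence $\En(g)\le\|w\|_\infty^2\En^\circ(\chi)$ in the first case, and $\E[\En(g)]\le K\En^\circ(\chi)$ in the second.

For fixed $g$, the density of $h^0+g$ with respect to $h^0$ has second moment $e^{\En(g)}$. The total variation distance between the two laws is at most $\En(g)^{1/2}$. Both claims follow by Cauchy--Schwarz.
\end{proof}

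\begin{lemma}[Decoupling]\label{l.dec}
There is an absolute constant $\ell$ with the following property. Let $\psi$ be a chart, and let $I_1,\dots,I_N\subset\R$ be intervals, possibly unbounded, at mutual distance at least $\ell$. Suppose that the event $E_k$ depends only on the interior vertices whose hexagons meet $\{\log|\psi|\in I_k\}$. Then, for every $\beta$,
\[
\PP_\beta\Bigl[\bigcap_kE_k\Bigr]\le\prod_k\PP_\beta[E_k]^{2/3}.
\]
\end{lemma}

\begin{proof}
We use the Gaussian form of the geometric Brascamp--Lieb inequality; see \cite{CDP}. If $X$ is a standard Gaussian vector and the $P_k$ are orthogonal projections with $\sum_kP_k\le p\,\mathrm{Id}$, then
\[
\E\prod_kf_k(P_kX)\le\prod_k\bigl(\E f_k(P_kX)^p\bigr)^{1/p}\qquad\text{for all }f_k\ge0.
\]
Let $U_k$ be the set of vertices on which $E_k$ depends. Let $P_k$ project onto the orthogonal complement of the functions that vanish on $U_k$. Then $E_k$ depends only on $P_kh^0$, and $P_kf$ has the least energy among the functions that agree with $f$ on $U_k$. It suffices to prove $\sum_k\En(P_kf)\le\frac32\En(f)$ for all $f$ vanishing on $\partial\Omega$.

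Interpolating by sines and cosines, choose functions $\theta_k$ on $\R$ such that $\sum_k\theta_k^2=1$, such that $\theta_k=1$ within distance $C_0$ of $I_k$, and such that the vector $(\theta_k)$ is $C/\ell$-Lipschitz. Put $\chi_k=\theta_k(\log|\psi|)$, so that $\chi_k=1$ on $U_k$. Expanding squares gives the IMS localization identity in the second step below:
\begin{align*}
\sum_k\En(P_kf)\le\sum_k\En(\chi_kf)
&=\En(f)+\sum_{uv\text{ inner}}f(u)f(v)\sum_k\bigl(\chi_k(u)-\chi_k(v)\bigr)^2\\
&\le\En(f)+\frac C{\ell^2}\sum_u\frac{f(u)^2}{\dist(u,\partial\Omega)^2}.
\end{align*}
Every simply connected planar domain satisfies Hardy's inequality $\int f^2/\dist(\cdot,\partial\Omega)^2\le16\int|\nabla f|^2$ \cite{An}. Applied to the affine extension of $f$, it bounds the last sum by $C\En(f)$. Now take $\ell$ large.
\end{proof}

\subsection{Quoted results}\label{ss.quoted}

\paragraph{Moments.}
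Let $|h_\partial|\le\bar\Lambda$. Let $V_+$ and $V_-$ be disjoint sets of interior vertices, such that each vertex of $V_\pm$ has a neighbor in $V_\mp$ or on the boundary. We call the event $\cK=\{h>0\text{ on }V_+,\ h<0\text{ on }V_-\}$ a {\bf sign conditioning}. Conditioning on arcs of interfaces is of this form. By \cite[Lemma 3.1]{SS09}, whose proof also allows one of the two sets to be empty,
\begin{equation}\label{e.mom}
\E[h(v)^2\mid\cK]\le C(\bar\Lambda)\qquad\text{for }v\in V_+\cup V_-.
\end{equation}

\paragraph{Convergence.}
From \cite[Theorems 1.2 and 1.3]{SS09} we use the convergence of $\phi\circ\gamma$ in $\dU$ for $a=b=\lambda$, and the locally uniform convergence of its driving term for $a,b\ge0$. The height gap theorem is stated in \S\ref{ss.gap}.

\paragraph{Tightness.}
For a stopping time $\tau$ of $\gamma$, let $U_\tau=D\setminus\gamma[0,\tau]$. Let $A=\{r<|z-z_0|<R\}$ be an annulus whose inner circle meets $\partial U_\tau$. A component of $U_\tau\cap A$ is {\bf avoidable} if it does not separate $\gamma(\tau)$ from $y_\partial$ in $U_\tau$. A family of random curves satisfies {\bf Condition G} if there is a $C$ such that the following holds for all such $\tau$ and $A$ with $R\ge Cr$. Given $\gamma[0,\tau]$, the probability that the rest of $\gamma$ crosses $A$ in an avoidable component is at most $1/2$.

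By \cite[Theorem 1.5 and Corollary 1.7]{KS}, the curves $\phi\circ\gamma$ are then tight for $\dU$, and every limit generates a Loewner chain with a continuous driving term. Moreover, convergence in $\dU$, convergence in the capacity parametrization and convergence of the driving terms are equivalent, and the limits correspond. By \cite[Proposition 2.6]{KS}, Condition G is conformally invariant, and the bound $1/2$ improves to a constant times a positive power of $r/R$.

\paragraph{SLE.}
For $\rho_1,\rho_2>-2$, the curve $\SLE(4;\rho_1,\rho_2)$ is simple and continuous \cite{WW}. With positive probability it follows a given simple path from $0$ into $\HH$ to any given accuracy. If $\rho_1<0$, the path may end on $\R_-$, and the curve may be required to hit $\R_-$ near its endpoint \cite[Lemmas 2.3 and 2.5]{MW}. Such a hit is immediately followed by infinitely many others. This is because the distance from the driving term to the left force point is locally absolutely continuous with respect to a multiple of a Bessel process of dimension less than $2$.

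\section{Crossing estimates}\label{s.cross}

\subsection{Admissible boundary values}

Let $\Delta=\{|z-i|<1/4\}$ and $Q=\{z\in\overline\HH:|z|<2\}$. For a chart $\psi$, define the events
\begin{align*}
\cS(\psi)&=\{\text{a positive path in $Q$ joins $\Delta$ to $\R$}\},\\
\cO(\psi)&=\{\text{a positive closed path in $\{1/4<|z-i|<1/2\}$ surrounds $\Delta$}\}.
\end{align*}
A number $\beta\le0$ is {\bf admissible} if $\PP_\beta[\cS(\psi)]$ is bounded away from $0$ over all $TG$-domains and all charts. In this section and the next, constants may depend on $\beta$.

\begin{lemma}[Easy connections]\label{l.easy}
Fix $\beta\in\R$.
\begin{enumerate}
\item For each $\rho_0$, we have $\PP_\beta[\cS(\psi)]\ge c(\rho_0)>0$ whenever $\rho(\psi)\le\rho_0$.
\item Let $U$ be a domain with compact closure in $\HH$, and fix two open discs in $U$. The $\PP_\beta$-probability that a positive path in $U$ joins them is bounded away from $0$ over all charts. So is $\PP_\beta[\cO(\psi)]$.
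\end{enumerate}
\end{lemma}

\begin{proof}
Each interior value has mean $\beta$ and variance at least $1/6$. By FKG, any $m$ interior vertices are all positive with probability at least $c^m$.

(1) Brownian motion from $i$ hits $\R$ before leaving $Q$ with a fixed positive probability. By Beurling's estimate, some path from $i$ to $\R$ in $Q$ therefore has a preimage of diameter at most $C\rho(\psi)$. It suffices that the boundedly many interior hexagons meeting this preimage be positive.

(2) For charts of bounded size the same reasoning applies, since $\diam\psi^{-1}(U)\le C\rho(\psi)$. For large charts, first use the boundary values $\pm\lambda$ on $\R_\pm$. With positive probability $\SLE(4)$ has a subarc in $U$ joining the discs, and this is an open condition for $\dU$. So the required positive path exists with probability bounded below. Lemma \ref{l.pert}(1), with a cutoff compactly supported in $\HH$, changes the boundary values to $\beta$. Finally, four suitable crossings of thin rectangles imply $\cO(\psi)$, and FKG applies.
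\end{proof}

\begin{lemma}\label{l.zero}
The value $0$ is admissible.
\end{lemma}

\begin{proof}
By Lemma \ref{l.easy}(1) we need only treat large charts. Consider the interface from $0$ to $\infty$ with $a=b=0$. For some $T$, with positive probability the hull $K_T$ of $\SLE(4;-1,-1)$ lies in $[-\frac18,\frac18]\times[0,\frac98]$ and has height at least $\frac78$.

Convergence of driving terms implies Carath\'eodory convergence of the hulls \cite[\S4.7]{SS09}. So, with probability bounded below, the interface up to capacity $T$ stays within $1/100$ of this rectangle and reaches height $\frac78-\frac1{100}$. Its highest point is then in $\Delta$. Pushing it to the right gives $\cS(\psi)$.
\end{proof}

\subsection{Annuli}

\begin{proposition}[Annuli]\label{p.ann}
Let $\beta$ be admissible. There are $C,\zeta>0$ such that the following hold in every $TG$-domain $\Omega$.
\begin{enumerate}
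\item For every chart $\psi$ and every $R>1$, the $\PP_\beta$-probability that a negative path joins $\{|\psi|\le1\}$ to $\{|\psi|\ge R\}$ is at most $CR^{-\zeta}$.
\item For every $z_0\notin\Omega$ and $R>r>0$, the $\PP_\beta$-probability that a negative path joins $\{|z-z_0|\le r\}$ to $\{|z-z_0|\ge R\}$ is at most $C/\log(R/r)$.
\end{enumerate}
\end{proposition}

The second statement requires an argument because $\Omega$ may cross the annulus in many channels. We handle them together by the length--area method.

\begin{proof}
(1) Intersect the four events $\cS(\psi\pm10)$ and $\cO(\psi\pm10)$ with the event that a positive path in $\{5<|z|<15,\ \Im z>1/2\}$ joins $\Delta-10$ to $\Delta+10$. By FKG and Lemma \ref{l.easy}, the intersection has probability at least some $c>0$. On it, a positive path joins $\R_-$ to $\R_+$ in $\{5<|z|<15\}$. Hence a negative crossing of $\{1\le|z|\le20\}$ has probability at most $1-c$. Apply this to the charts $(20e^\ell)^{-k}\psi$, $k\ge0$, and use Lemma \ref{l.dec}.

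(2) We may assume that $L=\log(R/r)$ is large. Fix a chart, and let $G=\log(\psi^{-1}-z_0)$. This function is univalent on $\HH$. Its image meets each vertical line in measure at most $2\pi$, since $e^G$ is injective.

For a Whitney square $T=[js,(j+1)s]\times[s,2s]$, where $j\in\Z$ and $s\in2^{\Z}$, write $s_T=s$, $x_T=js$ and $d_T=\diam G(T)$. By Koebe's theorems, $d_T\le C$, and $G(T)$ has area at least $cd_T^2$. Let $\mathcal T$ be the set of squares whose images meet the strip $\{\log r\le\Re w\le\log R\}$. Comparing areas gives
\begin{equation}\label{e.area}
\sum_{T\in\mathcal T}d_T^2\le CL.
\end{equation}

Suppose that a negative path as in (2) exists, and let $z,z'\in\HH$ be its endpoints in the chart. Choose $n\in\Z$ with $2^{n-1}<\max\{|z-z'|,\Im z,\Im z'\}\le2^n$. Join $z$ to $z'$ by going vertically to height $2^n$, then horizontally, then vertically. This broken line is covered by Whitney squares of sides $2^{n-k}$, $k\ge0$, with at most three for each $k$. The sum of $d_T$ over those of them in $\mathcal T$ is at least $L$. So one of them satisfies
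\[
d_T\ge c_1L\,2^{-k\zeta/2},\qquad\text{that is,}\qquad 2^k\ge(c_1L/d_T)^{2/\zeta}.
\]
Since $d_T\le C$ and $L$ is large, $k\ge4$. So $T$ lies above one of the endpoints, say $z$. Then $|z-x_T|\le3s_T$ and $|z'-x_T|\ge2^{n-2}=2^ks_T/4$. Consequently a negative path joins
\[
\{|w-x_T|\le3s_T\}\quad\text{to}\quad\{|w-x_T|\ge(c_1L/d_T)^{2/\zeta}s_T/4\}.
\]
For a given $T$, this has probability at most $Cd_T^2/L^2$, by (1). Sum over $\mathcal T$ using \eqref{e.area}.
\end{proof}

\subsection{Unforced crossings of the interface}

\begin{proposition}[Tightness]\label{p.G}
If $\beta=-\Lambda$ is admissible, then the family of all interfaces with boundary values obeying \eqref{e.bc} satisfies Condition G.
\end{proposition}

\begin{proof}
Let $\tau$ and $A$ be as in Condition G, with $R/r$ large.

First suppose that $r\le10^{-3}$. After time $\tau$, the path $\gamma$ can come within $2r$ of $\partial U_\tau$ only within $10r$ of $\gamma(\tau)$ or of $y_\partial$. If it crosses $A$, it therefore crosses the circle $|z-z_0|=100r$ exactly once. The arc of that circle which it crosses separates $\gamma(\tau)$ from $y_\partial$, so the crossing is not in an avoidable component.

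Assume from now on that $r>10^{-3}$. Let $A'=\{2r+10<|z-z_0|<R/2\}$, and let $L$ be the logarithm of the ratio of its radii. Then $L\to\infty$ as $R/r\to\infty$.

Let $\tau'\ge\tau$ be the first time at which $\gamma$ is at the midpoint of an edge of $TG$, and condition on $\gamma[0,\tau']$. Remove from $D$ the closed triangles traversed so far, and let $\Omega$ be the component containing the rest of $\gamma$. The removed triangles form a chain, glued along edges to the exterior of $D$, so $\Omega$ is a $TG$-domain. The points $\gamma(\tau')$ and $y_\partial$ divide $\partial\Omega$ into a left and a right arc, and $h\ge\beta$ on the right arc. By the Markov property,
\[
h\ge h^0+\beta+w\qquad\text{in }\Omega,
\]
where $w$ is the harmonic extension of the function equal to $h-\beta$ on the left arc and to $0$ on the right arc. Here $h^0$ is the zero boundary DGFF of $\Omega$, and is independent of $w$. By \eqref{e.mom} and Jensen's inequality, $\E[w(u)^2]\le C$ for all $u$.

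The left boundary of $U_\tau$ consists of $\partial_-$ and the left side of $\gamma[0,\tau]$, including the tip. The right boundary is defined similarly. An avoidable component cannot have access to both, since it would then contain a crosscut separating $\gamma(\tau)$ from $y_\partial$. By symmetry, it suffices to bound the probability of a crossing inside $V$, the union of the avoidable components that have no access to the left boundary.

We claim that no triangle of $\Omega$ meeting $V\cap A'$ has a vertex $v$ on the left arc. Such a $v$ would either lie on $\partial_-$, or be the left endpoint of an edge crossed by $\gamma[0,\tau']$. In the second case we can go from $v$ to the midpoint of that edge and, if necessary, back along $\gamma[\tau,\tau']$. In both cases a path of length at most $3$ in $U_\tau\cap A$ leads from $V$ to the left boundary. This proves the claim.

Choose a function of $\log|z-z_0|$ that is $C/L$-Lipschitz, vanishes outside $A'$, and equals $1$ on the middle half of $A'$ in logarithmic scale. Let $\chi$ equal this function at the interior vertices of $\Omega$ in $V$, and $0$ elsewhere. An inner edge with an endpoint in $V\cap A'$ lies in $V$, so $\En^\circ(\chi)\le C/L$. By the claim, $w$ vanishes at the boundary vertices adjacent to $\{\chi\ne0\}$.

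Suppose that $\gamma$ crosses $A$ in $V$. By the claim again, the negative hexagons along its crossing of the middle third of $A'$ belong to interior vertices of $\Omega$, and $\chi=1$ at these vertices. The existence of a negative crossing by such hexagons is a decreasing event that depends only on $\{\chi=1\}$. Apply Lemma \ref{l.pert}(2), and then Proposition \ref{p.ann}(2) centered at a point of $\partial U_\tau$ on the inner circle of $A$. The probability is at most $C/\sqrt L+C/L$, which is less than $1/4$ for large $L$.
\end{proof}

Lemma \ref{l.zero}, Proposition \ref{p.G} and the results quoted in \S\ref{ss.quoted} give the following special case of Theorem \ref{t.main}. We use it in the next section.

\begin{corollary}\label{c.pos}
For $a,b\ge0$, the curve $\phi\circ\gamma$ converges in law for $\dU$ to $\SLE(4;a/\lambda-1,b/\lambda-1)$ as $r_D\to\infty$.
\end{corollary}

\section{The height gap for negative boundary values}\label{s.attach}

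\subsection{Contact with the boundary}

The next proposition is the main step. Its form is that of a finite-size criterion in percolation.

\begin{proposition}[Contact]\label{p.contact}
Every $\beta\in(-\lambda,0)$ is admissible.
\end{proposition}

\begin{proof}
Let $\psi$ be a chart and let $r\in(0,1/4)$. For $x\in X_r:=\frac r4\Z\cap[-\frac32,\frac32]$, let $\psi_x=(\psi-x)/r$, and let $\cA_x$ be the event that a positive path in $Q$ joins $\Delta$ to $x+r\Delta$. Let $N_r$ be the number of $x\in X_r$ for which $\cA_x$ holds.

\medskip\noindent{\em Step 1: many approaches.}
We claim that there is a $c_1>0$ with the following property. For every $k$ there are $r$ and $\rho_0$ such that
\begin{equation}\label{e.many}
\PP_\beta[N_r\ge k]\ge c_1\qquad\text{whenever }\rho(\psi)>\rho_0.
\end{equation}

Consider the interface from $10$ to $\infty$, with boundary values $\beta$ on $(-\infty,10)$ and $\lambda$ on $(10,\infty)$. Here $a=-\beta\in(0,\lambda)$ and $b=\lambda$. By Corollary \ref{c.pos}, the interface converges uniformly to an $\SLE(4;\rho_1,0)$ curve $\eta$ with $\rho_1\in(-1,0)$. With some probability $p>0$, the curve $\eta$ has a subarc in $Q$ that meets $\Delta$ and contains infinitely many points of $(-1,1)$.

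Each of these points is a limit of points of the subarc that lie in $\HH$. Also, the discs $x+r\Delta$ cover the segment $[-\frac54,\frac54]+ir$. So on this event the number of discs met by the subarc tends to infinity as $r\to0$. Given $k$, choose $r$ so that, with probability at least $p/2$, some subarc in $Q$ meets $\Delta$ and at least $k$ of the discs. This is an open condition for $\dU$. Hence, for these boundary values, $N_r\ge k$ has probability at least $p/4$ in all large charts.

The two sets of boundary values differ only on $(10,\infty)$. Apply Lemma \ref{l.pert}(1) with a fixed cutoff equal to $1$ on $\{|z|\le3\}$ and to $0$ on $\{|z|\ge4\}$. This gives \eqref{e.many}, with $c_1$ independent of $k$.

\medskip\noindent{\em Step 2: separated attempts.}
Put $\cF_x=\cA_x\cap\cO(\psi_x)$ and $\cS_x=\cS(\psi_x)$. The paths in $\cA_x$ and $\cS_x$ both meet the closed path in $\cO(\psi_x)$, and $x+rQ\subset Q$. Hence
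\begin{equation}\label{e.glue}
\cF_x\cap\cS_x\subset\cS(\psi).
\end{equation}
Fix an integer $m\ge8(e^\ell+1)$. If $|x-x'|\ge mr/4$, then Lemma \ref{l.dec}, in the chart $\psi-x$, gives
\begin{equation}\label{e.pair}
\PP_\beta[\cS_x\cap\cS_{x'}]\le\bigl(\PP_\beta[\cS_x]\,\PP_\beta[\cS_{x'}]\bigr)^{2/3}.
\end{equation}
By FKG and Lemma \ref{l.easy}, $\PP_\beta[\cF_x]\ge c_2\PP_\beta[\cA_x]$.

Now fix $k\ge3m/(c_1c_2)$, take $r$ and $\rho_0$ from Step 1, and let $M=|X_r|$. All these numbers depend only on $\beta$. If $\rho(\psi)>\rho_0$, then $\sum_{x\in X_r}\PP_\beta[\cF_x]\ge3m$. Split $X_r$ into $m$ classes of spacing $mr/4$, and keep a class whose sum is at least $3$. Discard its points with $\PP_\beta[\cF_x]<1/M$. We obtain a set $X$ on which \eqref{e.pair} holds for all pairs, and for which
\begin{equation}\label{e.two}
\sum_{x\in X}\PP_\beta[\cF_x]\ge2,\qquad\min_{x\in X}\PP_\beta[\cF_x]\ge1/M.
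\end{equation}

\medskip\noindent{\em Step 3: the recursion.}
Fix the domain $\Omega$, and let $q$ be the infimum of $\PP_\beta[\cS(\psi)]$ over its charts. Then $q>0$, because every $\cS(\psi)$ holds when all interior vertices are positive.

Let $\rho(\psi)>\rho_0$. If $\PP_\beta[\cS_x]\ge2Mq$ for some $x\in X$, then \eqref{e.glue}, \eqref{e.two} and FKG give $\PP_\beta[\cS(\psi)]\ge2q$. Otherwise, inclusion--exclusion, FKG and \eqref{e.glue}--\eqref{e.two} give
\[
\PP_\beta[\cS(\psi)]\ge\sum_{x\in X}\PP_\beta[\cF_x]\,\PP_\beta[\cS_x]-\sum_{x<x'}\PP_\beta[\cS_x\cap\cS_{x'}]\ge2q-M^2(2Mq)^{4/3}.
\]
Charts with $\rho(\psi)\le\rho_0$ are covered by Lemma \ref{l.easy}(1). Taking the infimum over all charts,
\[
q\ge\min\bigl\{c(\rho_0),\ 2q-M^2(2Mq)^{4/3}\bigr\}.
\]
As $q>0$, it follows that $q\ge\min\{c(\rho_0),\,1/(16M^{10})\}$. This bound does not depend on $\Omega$.
\end{proof}

\subsection{Narrows}

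We now show that a long path running close to the boundary is joined to it by a short positive path, even under a sign conditioning. The auxiliary domain $D'$ below allows part of the boundary to be the positive side of an interface.

\begin{proposition}[Narrows]\label{p.narrows}
Let $0\le\Lambda<\lambda$, $\bar\Lambda<\infty$ and $\eps>0$. There is a $\delta>0$ such that the following holds. Let $h$ be a DGFF on a $TG$-domain $D$ with $|h_\partial|\le\bar\Lambda$, and let $\cK$ be a sign conditioning. Let $D'\subset D$ be a $TG$-domain, let $\alpha'$ be a path in $D'$, and let $d\le\diam\alpha'$. Suppose that for every $z\in\alpha'$:
\begin{itemize}
\item $\dist(z,\partial D')+1\le\delta d$;
\item the component of $z$ in $D'\cap B(z,d)$ contains no vertex of $V_+\cup V_-$;
\item each vertex of $\partial D'$ on the boundary of that component either is in $V_+$, or is a vertex of $\partial D$ with $h_\partial\ge-\Lambda$.
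\end{itemize}
Then, given $\cK$, with probability at least $1-\eps$ a positive path of $D'$ of diameter less than $d/2$ joins $\alpha'$ to $\partial D'$.
\end{proposition}

\begin{proof}
Let $\beta=-\Lambda$. It is admissible by Lemma \ref{l.zero} and Proposition \ref{p.contact}.

\medskip\noindent{\em One attempt.}
We claim that there are $c,M>0$ with the following property. Let $\Omega$ be a $TG$-domain, let $z\in\Omega$, and let $t\ge\dist(z,\partial\Omega)+1$. Suppose that $\alpha'$ contains $z$ and leaves $B(z,Mt)$. Then, with $\PP_\beta$-probability at least $c$, a positive path in $B(z,Mt)$ joins $\alpha'$ to $\partial\Omega$.

To see this, take a chart with $\psi(z)=i$. The event $\cS(\psi)\cap\cO(\psi)$ has probability at least some $2c>0$. The closed path in $\cO(\psi)$ surrounds $z$ and lies in $B(z,Ct)$, so it meets $\alpha'$. From a common point, follow a positive path towards $\partial\Omega$ until it first meets a boundary hexagon, and then go straight to the center of that hexagon.

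Before its last segment, this path is a negative path of $-h$, a field with boundary value $-\beta\ge0$. Apply Proposition \ref{p.ann}(2) for the value $0$, centered at the boundary point nearest to $z$. It shows that the probability of such a path leaving $B(z,Mt-1)$ is at most $C/\log M$. This is less than $c$ for large $M$, which proves the claim.

\medskip\noindent{\em Many attempts.}
Fix $N$ with $(1-c)^N<\eps/2$, and put $s=d/(10N)$. Choose $z_1,\dots,z_N\in\alpha'$ at mutual distance at least $10s$. Let $H_j$ be a hexagonal $TG$-domain with $B(z_j,s)\subset H_j\subset B(z_j,2s)$, and let $\Omega_j$ be the component of $z_j$ in $D'\cap H_j$. The $\Omega_j$ are disjoint $TG$-domains, and none contains a vertex of $V_+\cup V_-$.

Given $\cK$, we may therefore write $h=h_j^0+\tilde h_j$ on $\Omega_j$. Here $\tilde h_j$ is the harmonic extension of $h$ from $\partial\Omega_j$. The zero boundary fields $h^0_j$ are independent of one another and of $(\tilde h_1,\dots,\tilde h_N)$. Let $w_j$ be the harmonic extension of the function equal to $h-\beta$ on $\partial\Omega_j\setminus\partial D'$ and to $0$ on the rest of $\partial\Omega_j$. By hypothesis, $\tilde h_j\ge\beta+w_j$. We claim that
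\begin{equation}\label{e.wj}
\E[w_j(u)^2\mid\cK]\le C\qquad\text{for all vertices $u$ of }\Omega_j\cap B(z_j,s/4).
\end{equation}

By \eqref{e.mom}, $\tilde h_j-w_j$ has bounded second moments. So does the harmonic extension $\bar h$ of $h$ from the vertex set $U=\partial D\cup V_+\cup V_-$. The difference $\tilde h_j(u)-\bar h(u)$ is a centered Gaussian independent of $\cK$. Its variance is $\frac16\E_u[G_U(S_\sigma,u)]$, where $G_U$ is the Green function of simple random walk $S$ killed on $U$, and $\sigma$ is the exit time from $\Omega_j$.

The quantity $G_U(S_\sigma,u)$ vanishes unless $S_\sigma\in\partial H_j$, in which case $|S_\sigma-u|\ge s/2$. Moreover, $U$ contains the vertices of an arc of $\partial\Omega_j$ that runs from $B(z_j,\delta d)$ to distance $s$ from $z_j$. The standard Green function bound (compare \cite[Lemma 2.3]{SS09}) now gives $G_U(S_\sigma,u)\le C$. This proves \eqref{e.wj}.

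Let $\chi_j$ be a logarithmic cutoff equal to $1$ on $B(z_j,M\delta d+1)$ and to $0$ outside $B(z_j,s/8)$. Since $M$ and $N$ are fixed and $\delta d\ge1$, we have $\En^\circ(\chi_j)\to0$ uniformly as $\delta\to0$. Make one attempt in each $\Omega_j$, with $t=\delta d$. Apply monotonicity, and then Lemma \ref{l.pert}(2) on the disjoint union of the $\Omega_j$. The probability that all attempts fail is at most
\[
(1-c)^N+\Bigl(C\sum_j\En^\circ(\chi_j)\Bigr)^{1/2},
\]
which is less than $\eps$ for small $\delta$. Also, for small $\delta$ a successful path stays away from $\partial H_j$. So it ends on $\partial D'$ and is positive in $D'$.
\end{proof}

\subsection{The height gap theorem}\label{ss.gap}

We recall the assertion of \cite[Lemma 3.9]{SS09} about a constant $\Lambda_0$. Let $|h_\partial|\le\bar\Lambda$, with $h_\partial\ge-\Lambda_0$ on $\partial_+$. Let $\cK$ be the event that given oriented dual paths, with union $\bar\gamma$, are contained in interfaces. Let $\alpha$ be a simple path in $D\setminus\bar\gamma$ with both ends on $\partial_+$, cutting off a domain $A$ whose closure misses $\bar\gamma\cup\partial_-$. Let $\alpha_1$ and $\alpha_2$ be subarcs containing the two ends of $\alpha$, and let $\alpha'$ be a subarc covered by hexagons centered outside $A$.

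Put $d_1=\sup_{z\in\alpha'}\dist(z,\partial_+)$. Let $d^*$ be the infimum of the diameters of the paths from $\alpha'$ to $\bar\gamma\cup\partial D$ that have no subpath joining $\alpha\setminus(\alpha_1\cup\alpha_2)$ to $\partial_+$ in $A$. The assertion is this.

\begin{quote}
{\bf (N)} For every $\eps>0$ there is a $\delta>0$ such that, whenever
\[
d_1+1\le\delta\min\{d^*,\dist(\alpha_1,\alpha'),\dist(\alpha_2,\alpha'),\diam\alpha'\},
\]
the probability given $\cK$ that a negative path joins $\alpha_1$ to $\alpha_2$ in $A$ is less than $\eps$.
\end{quote}

In \cite{SS09} this is proved for a sufficiently small $\Lambda_0>0$.

\begin{corollary}\label{c.N}
Assertion {\rm(N)} holds for every $\Lambda_0\in[0,\lambda)$ and every $\bar\Lambda$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{p.narrows} with $D'=D$ and $d=\frac13\min\{d^*,\diam\alpha'\}$. The first hypothesis holds when $\delta$ is small. By the definition of $d^*$, a path from $\alpha'$ of diameter less than $d^*$ can first meet $\bar\gamma\cup\partial D$ only on $\partial_+$. This gives the other two hypotheses.

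The resulting positive path also has diameter less than $d^*$. So it contains a subpath joining $\alpha\setminus(\alpha_1\cup\alpha_2)$ to $\partial_+$ in $A$, and this subpath separates $\alpha_1$ from $\alpha_2$.
\end{proof}

The height gap theorem \cite[Theorem 3.28]{SS09} assumes that $h_\partial\in[-\Lambda_0,\bar\Lambda]$ on $\partial_+$ and $h_\partial\in[-\bar\Lambda,\Lambda_0]$ on $\partial_-$. There $\Lambda_0$ is, by definition, a constant for which (N) holds; see assumption $(\partial)$ in \cite[\S3.7]{SS09}. The estimate (N) is what allows barriers to end on $\partial D$ \cite[Remark 3.12]{SS09}, and the value of $\Lambda_0$ plays no other part in the proof. With Corollary \ref{c.N}, that theorem therefore reads as follows.

\begin{theorem}[Height gap]\label{t.gap}
Assume \eqref{e.bc} with $\Lambda<\lambda$, and let $T$ be a stopping time of $\gamma$. Let $m_T(v)$ be the conditional expectation of $h(v)$, given $\gamma[0,T]$ and the values of $h$ at the vertices adjacent to it. Let $F_T$ be equal to $h_\partial$ on $\partial D$, to $\lambda$ at the interior vertices adjacent to $\gamma[0,T]$ on the right, and to $-\lambda$ at those on the left, and let it be discrete harmonic elsewhere. Then $m_T(v)-F_T(v)\to0$ in probability as $\dist(v,\partial D)\to\infty$, with $\Lambda$ and $\bar\Lambda$ fixed.
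\end{theorem}

\section{Recognizing the limit}\label{s.limit}

\begin{proof}[Proof of Theorem \ref{t.general}]
By Lemma \ref{l.zero} and Propositions \ref{p.contact} and \ref{p.G}, Condition G holds. The fields converge in law to $\Gamma+u$, since their means and covariances converge. This gives tightness.

Parametrize $\eta_n=\phi_n\circ\gamma_n$ by capacity, and let $W^n$ be its driving term and $g^n_t$ its Loewner maps. Pass to a subsequence along which the fields, the curves and the driving terms converge jointly, to $(\Gamma+u,\eta,W)$. We may assume that the convergence is almost sure.

A small half-annulus around a point $x\in\R\setminus\{0\}$ is avoidable at time $0$. By the power law form of Condition G, $\PP[x\in\eta]=0$. Hence $\eta\cap\R$ almost surely has Lebesgue measure zero.

\medskip\noindent{\em The mean.}
Fix $t$. Let $T=T_n$ be the first time after capacity $t$ at which $\gamma_n$ is at the midpoint of an edge; then $T_n\to t$. Let $z\in\HH\setminus K_t$, and let $v_n$ be a vertex nearest to $\phi_n^{-1}(z)$. Run simple random walk from $v_n$ until it reaches a vertex $\xi_n$ that lies on $\partial D_n$ or is adjacent to $\gamma_n[0,T]$. Let $s_n=\pm1$ be the sign of the hexagon of $\xi_n$. Since $u_n$ is discrete harmonic,
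\begin{equation}\label{e.FT}
F_T(v_n)=u_n(v_n)+\E_{v_n}\bigl[(\lambda s_n-u_n(\xi_n))\,1_{\{\xi_n\notin\partial D_n\}}\bigr].
\end{equation}

Couple the images of the walks so that they converge to a Brownian motion from $z$. Let $\xi$ be its exit point from $\HH\setminus K_t$, and let $s=\pm1$ according as it exits to the right or to the left of the tip. Because $\eta\cap\R$ is null, almost surely either $\xi\in\HH$ or $\xi\in\R\setminus\eta$. In the first case, Beurling's estimate shows that with probability tending to $1$ the walk stops next to the interface, near $\xi$. In the second case it stops on $\partial D_n$, near $\xi$. Thus
\[
\phi_n(\xi_n)\to\xi\quad\text{and}\quad 1_{\{\xi_n\notin\partial D_n\}}\to1_{\{\xi\in\HH\}}\quad\text{in probability}.
\]

The functions $u_n\circ\phi_n^{-1}$ are bounded and converge locally uniformly. So the term containing $u_n(\xi_n)$ in \eqref{e.FT} converges. So does $\E_{v_n}[s_n1_{\{\xi_n\in\partial D_n\}}]$, since on that event $s_n$ is the sign of $\phi_n(\xi_n)$. Discrete and continuous harmonic measures of boundary arcs are uniformly close in large simply connected domains \cite{CS}. Therefore
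\[
\E_{v_n}[s_n]=1-\tfrac2\pi\arg\bigl(g^n_T(z)-W^n_T\bigr)+o(1)\longrightarrow\E_z[s].
\]
Altogether,
\[
F_T(v_n)\longrightarrow u_t(z):=u(z)+\E_z\bigl[(\lambda s-u(\xi))1_{\{\xi\in\HH\}}\bigr].
\]
The limit is the bounded harmonic function on $\HH\setminus K_t$ with boundary values $\pm\lambda$ on the two sides of the curve and $F$ on $\R$.

\medskip\noindent{\em The conditional law.}
Given $\gamma_n[0,T]$ and the adjacent values, $h_n$ is $m_T$ plus a zero boundary DGFF on the remaining vertices. Let $f$ be a test function on $\HH$. By Theorem \ref{t.gap} and \eqref{e.mom}, $\E|m_T(v)-F_T(v)|\to0$, uniformly over the vertices $v$ whose images lie in a fixed compact subset of $\HH$.

Consider the event that $K_t$ misses the support of $f$. On it, the conditional mean of $(h_n\circ\phi_n^{-1},f)$ converges in probability to $(u_t,f)$. The slit domains converge in the Carath\'eodory sense, so their Green functions converge \cite{CS}. Hence the conditional variance converges to $\sigma_t^2(f)$, the variance for the zero boundary GFF of $\HH\setminus K_t$. It follows that
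\[
\E\bigl[e^{i(\Gamma+u,f)}\,\Phi\bigr]=\E\bigl[e^{i(u_t,f)-\sigma_t^2(f)/2}\,\Phi\bigr]
\]
for every bounded continuous function $\Phi$ of $\eta|_{[0,t]}$ that vanishes off this open event.

This is the level line property at the deterministic time $t$. It extends to stopping times with countably many values by summation. It then extends to all finite stopping times by approximation from above, since $u_t$ and $\sigma_t^2$ are right-continuous in $t$. This proves (1).

Letting $n\to\infty$ in the bounds on $u_n$ implied by \eqref{e.bc}, we see that $F\ge-\Lambda$ almost everywhere on $\R_+$ and $F\le\Lambda$ almost everywhere on $\R_-$. If $F$ is regulated, the level line is therefore unique, by \S\ref{ss.precise}. All subsequential limits agree, which proves (2).
\end{proof}

\section{Sharpness of the threshold}\label{s.sharp}

\begin{lemma}\label{l.degenerate}
Fix $\rho_1>-2$ and $\eps,R>0$. As $\rho_2\downarrow-2$, the probability that $\SLE(4;\rho_1,\rho_2)$ stays within distance $\eps$ of $\R_+$ until it leaves $B(0,R)$ tends to $1$.
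\end{lemma}

\begin{proof}
We use the coordinates of \cite[\S4.2]{SS09}. Let $x_t\le W_t\le y_t$ be the force points and the driving term, and let $\kappa_j=1+\rho_j/2>0$. The defining equations are $dx=2\,dt/(x-W)$, $dy=2\,dt/(y-W)$ and
\begin{equation}\label{e.sde}
2B_t=W_t-x_t-y_t+\kappa_1x_t+\kappa_2y_t,
\end{equation}
where $B$ is a standard Brownian motion. With $Y=(2W-x-y)/(y-x)\in[-1,1]$, they give
\[
d(x+y)=Y\,d(y-x),\qquad dt=\tfrac18(1-Y^2)(y-x)\,d(y-x).
\]
Let $\tau_l\le l^2/16$ be the time at which $y-x=l$. By scaling, $\mu=\E[Y_{\tau_l}]$ does not depend on $l$. At time $\tau_l$ we thus have $\E[x+y]=\mu l=\E[2W-x-y]$. Consequently
\[
\E[W-x-y]=0,\qquad \E[x]=(\mu-1)l/2,\qquad \E[y]=(\mu+1)l/2.
\]
Optional stopping in \eqref{e.sde} gives $1-\mu=2\kappa_2/(\kappa_1+\kappa_2)$, which tends to $0$. Hence $\E|x_{\tau_l}|\to0$ and $\E[\tau_l]\le(1-\mu)l^2/8\to0$.

The hull at time $\tau_l$ lies in $\{\Re z\ge x_{\tau_l},\ \Im z\le2\sqrt{\tau_l}\}$ and reaches distance $l/4$ from the origin. Take $l>4R$.
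\end{proof}

\begin{proof}[Proof of Theorem \ref{t.sharp}]
We identify curves with their images under $\phi$, and measure distances with $d_*$. Let $J=[0,\infty]$. Fix a small $\delta>0$ and a finite $\delta$-net of $J$. For $b'\in(-\lambda,0)$, let $h'\ge h$ be the field obtained by raising the boundary value $b$ to $b'$, and let $\gamma'$ be its interface.

All boundary values of $-h'$ are at least $\min\{a,0\}$, which is admissible. Apply Proposition \ref{p.ann}(1) to $-h'$ around each point of the net. We obtain an $\eps\in(0,\delta)$, independent of $b'$ and $D$, for which the following event $\mathcal G$ has probability at least $1-\delta$. No negative path of $-h'$ joins the $2\eps$-neighborhood of a point of the net to the complement of its $\delta$-neighborhood.

An arc of $\gamma$ or $\gamma'$ that meets no hexagon of $\partial_+$ is a negative path of $-h'$. So on $\mathcal G$:
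\begin{quote}
$(*)$ Every arc of $\gamma$ or $\gamma'$ that stays within $\eps$ of $J$ and has diameter greater than $10\delta$ meets a hexagon of $\partial_+$.
\end{quote}

By Lemma \ref{l.degenerate} and Theorem \ref{t.general}, we can fix $b'$ near $-\lambda$ so that the following holds for large $r_D$. With probability at least $1-\delta$, the curve $\gamma'$ stays within $\eps$ of $J$ until it reaches $\{|z|=5\}$. The same argument applies to the reversal of $\gamma'$, after the reflection $z\mapsto1/\bar z$. So, with probability at least $1-\delta$, the reversal stays within $\eps$ of $J$ until it reaches $\{|z|=1/5\}$.

Suppose that these two events and $\mathcal G$ hold. By $(*)$, the initial piece of $\gamma'$ meets a hexagon of $\partial_+$ to the right of $2$, and the final piece meets one to the left of $1/2$. An interface meets the hexagons of $\partial_+$ in their order along the boundary. So the two pieces overlap, and all of $\gamma'$ lies within $\eps$ of $J$.

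The same is then true of $\gamma$, which lies between $\gamma'$ and $\partial_+$ because $h\le h'$. By $(*)$, each arc of $\gamma$ between successive visits to hexagons of $\partial_+$ has diameter at most $10\delta$. These visits occur in order. Hence $\dU(\gamma,J)\le C\delta$ with probability at least $1-3\delta$, for large $r_D$. As $\delta$ is arbitrary, the theorem follows.
\end{proof}

\begin{thebibliography}{DWW}

\bibitem[An]{An} A.~Ancona. On strong barriers and an inequality of Hardy for domains in $\R^n$. \emph{J. London Math. Soc.} 34 (1986).

\bibitem[ALS]{ALS} J.~Aru, T.~Lupu and A.~Sep\'ulveda. The first passage sets of the 2D Gaussian free field: convergence and isomorphisms. \emph{Comm. Math. Phys.} 375 (2020). arXiv:1805.09204.

\bibitem[CS]{CS} D.~Chelkak and S.~Smirnov. Discrete complex analysis on isoradial graphs. \emph{Adv. Math.} 228 (2011).

\bibitem[CDP]{CDP} W.-K.~Chen, N.~Dafnis and G.~Paouris. Improved H\"older and reverse H\"older inequalities for Gaussian random vectors. \emph{Adv. Math.} 280 (2015). arXiv:1306.2410.

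\bibitem[DWW]{DWW} J.~Ding, M.~Wirth and H.~Wu. Crossing estimates from metric graph and discrete GFF. arXiv:2001.06447.

\bibitem[KS]{KS} A.~Kemppainen and S.~Smirnov. Random curves, scaling limits and Loewner evolutions. \emph{Ann. Probab.} 45 (2017). arXiv:1212.6215.

\bibitem[Mi]{Mi} J.~Miller. Universality for SLE(4). arXiv:1010.1356.

\bibitem[MW]{MW} J.~Miller and H.~Wu. Intersections of SLE paths: the double and cut point dimension of SLE. \emph{Probab. Theory Related Fields} 167 (2017).

\bibitem[OAI]{OAI} OpenAI. Uniform real Lipschitz surfaces on the triangular lattice. Preprint, 2026, github.com/openai/math.

\bibitem[Pi]{Pi} L.~D.~Pitt. Positively correlated normal variables are associated. \emph{Ann. Probab.} 10 (1982).

\bibitem[PW]{PW} E.~Powell and H.~Wu. Level lines of the Gaussian free field with general boundary data. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 53 (2017). arXiv:1509.02462.

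\bibitem[SS09]{SS09} O.~Schramm and S.~Sheffield. Contour lines of the two-dimensional discrete Gaussian free field. \emph{Acta Math.} 202 (2009), 21--137. arXiv:math/0605337.

\bibitem[SS13]{SS13} O.~Schramm and S.~Sheffield. A contour line of the continuum Gaussian free field. \emph{Probab. Theory Related Fields} 157 (2013). arXiv:1008.2447.

\bibitem[ShS]{ShS} S.~Sheffield and N.~Sun. Strong path convergence from Loewner driving function convergence. \emph{Ann. Probab.} 40 (2012), 578--610.

\bibitem[WW]{WW} M.~Wang and H.~Wu. Level lines of Gaussian free field I: zero-boundary GFF. \emph{Stochastic Process. Appl.} 127 (2017). arXiv:1412.3839.

\end{thebibliography}

\end{document}
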